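\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal Z}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\X}{\mathfrak X}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ho}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Lie centralizers]{Lie centralizers and accessible partially hyperbolic systems}
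\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be any accessible, partially hyperbolic $C^2$ diffeomorphism of a closed manifold. We prove that the homeomorphisms that commute with $f$ and preserve its stable and unstable foliations form a Lie group of dimension at most $\dim E^c$. This group contains the $C^1$ centralizer of $f$.

We then give conditions under which the smooth centralizers are closed in this group. It follows that the theorem of Damjanovi\'c, Wilkinson and Xu on perturbations of isometric extensions holds over every Anosov diffeomorphism, with no condition on the spectrum or on the base manifold. It also follows that the $C^\infty$ centralizer is a $C^0$-closed Lie group whenever $f$ is smooth and $\dim E^c=1$.

Finally, assuming the Hilbert--Smith conjecture, we classify the homeomorphisms whose $C^0$ centralizer is transitive.
\end{abstract}

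\maketitle
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected manifold, and $\Z^s(f)$ is the group of $C^s$ diffeomorphisms of $M$ (homeomorphisms, if $s=0$) that commute with $f$. This paper concerns the following question.

\medskip
\centerline{\em Which dynamical properties of $f$ make its centralizer a Lie group?}
\medskip

Hyperbolicity is one such property: an Anosov diffeomorphism is expansive, so its centralizer is discrete. Partial hyperbolicity is not, because the product of an Anosov diffeomorphism with the identity of a circle commutes with all of $\Diff(S^1)$. The usual way to exclude such products is to assume accessibility. Definitions are collected in Section~\ref{s:pre}.

Damjanovi\'c, Wilkinson and Xu \cite[Theorem 2]{DWX} considered an accessible isometric extension $f_0$ of an Anosov diffeomorphism of a nilmanifold, with narrow or $\frac12$-pinched spectrum. They proved that if $s$ is large and $f$ is smooth and $C^1$-close to $f_0$, then $\Z^s(f)$ is a $C^0$-closed Lie group of dimension at most $\dim E^c$. Wang \cite{Wa1,Wa2} allowed noncompact center leaves. Her theorem describes the center-fixing centralizer of an accessible diffeomorphism that is dynamically coherent and bunched, has narrow band spectrum, and has global holonomy along a center leaf.

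Our first theorem says that accessibility alone confines the symmetries of $f$ to a Lie group. Let $\Z_\ast(f)$ be the group of all $g\in\Z^0(f)$ that preserve the stable and unstable foliations of $f$. It contains $\Z^1(f)$.

\begin{maintheorem}\label{t:lie}
Let $f\in\Diff^2(M)$ be partially hyperbolic and accessible. Then $\Z_\ast(f)$ is closed in $\Ho(M)$ and, in the $C^0$ topology, is a Lie group with countably many components.

If $k=\dim\Z_\ast(f)$, then $E^c$ contains $k$ continuous $Df$-invariant vector fields that are linearly independent at every point. In particular $k\le\dim E^c$.
\end{maintheorem}

The theorem needs no center foliation, no bunching and no invariant volume. It bounds $k$ by the multiplicity of the zero Lyapunov exponent of any ergodic measure. Thus one hyperbolic periodic point is enough to make $\Z^1(f)$ discrete in the $C^0$ topology.

By Theorem~\ref{t:lie}, $\Z^s(f)$ is a Lie subgroup of $\Diff^s(M)$ as soon as it is $C^0$-closed. So we must ask whether a uniform limit of smooth symmetries is smooth. In \cite{DWX,Wa1} this is where normal forms, and hence the spectral hypotheses, enter. We replace them with an a priori estimate that holds for every spectrum.

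\begin{maintheorem}\label{t:finite}
Every partially hyperbolic $f\in\Diff^\infty(M)$ has an integer $s_0$, which can be taken constant on a $C^1$ neighborhood of $f$, with the following property. Suppose that $f$ is accessible, dynamically coherent and $r$-bunched, and that $s_0\le s<r<\infty$ are integers. Then $\Z^s(f)$ is a $C^0$-closed Lie subgroup of $\Diff^s(M)$, and its identity component lies in $\Diff^{r-1}(M)$.
\end{maintheorem}

This removes both the nilmanifold and the spectral hypothesis from the theorem of \cite{DWX}.

\begin{maintheorem}\label{t:iso}
Let $f_0\in\Diff^\infty(M)$ be an accessible isometric extension of an arbitrary Anosov diffeomorphism. There is $s_0$ such that, for all integers $r\ge s\ge s_0$ and all $f\in\Diff^\infty(M)$ sufficiently $C^1$-close to $f_0$, the group $\Z^s(f)$ is a $C^0$-closed Lie subgroup of $\Diff^s(M)$ with countably many components. Its identity component $G$ has the following properties.
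\begin{enumerate}
\item $G$ is compact and acts freely. It makes $M$ an $f$-invariant $C^r$ principal $G$-bundle whose fibers lie in center leaves.
\item If $\dim G=\dim E^c$, then the bundle is $C^\infty$, and $f$ is a bundle automorphism covering an Anosov diffeomorphism.
\end{enumerate}
\end{maintheorem}

These results draw their regularity from the holonomies between center leaves, which are usually only finitely differentiable. For the $C^\infty$ centralizer we use other arguments, and they need no center foliation.

\begin{maintheorem}\label{t:smooth}
Let $f\in\Diff^\infty(M)$ be partially hyperbolic and accessible. Then $\Z^\infty(f)$ is a $C^0$-closed Lie subgroup of $\Diff^\infty(M)$, of dimension at most $\dim E^c$, in each of the following cases:
\begin{enumerate}[(a)]
\item $\dim E^c=1$, or more generally $\dim\Z_\ast(f)\in\{0,\dim E^c\}$;
\item $f$ is $\infty$-bunched;
\item $f$ is locally accessible on some nonempty open set;
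\item $f$ is pinched (Definition~\ref{d:pinched}).
\end{enumerate}
\end{maintheorem}

\begin{remark}
Cases (a) and (c) put no condition on the rates of $f$. Pinching is $C^1$-open, does not imply center bunching, and holds for every partially hyperbolic affine map of a compact quotient $G/\Gamma$ by a lattice. For perturbations of accessible affine maps the conclusion is asserted in \cite{DWWX1}; see \cite{Wa1,Wa2} for Weyl chamber flows and \cite{DWWX2} for unperturbed affine maps and frame flows.
\end{remark}

\begin{remark}
We expect Theorem~\ref{t:smooth} to hold without any of (a)--(d), but we have not proved this. In general we show that the closure of $\Z^\infty(f)$ is a Lie group whose elements are smooth along stable and unstable leaves (Proposition~\ref{p:leaf}). What is missing is their smoothness in the center direction.
\end{remark}

\begin{remark}
Conjecture 1 of \cite{DWWX1} predicts a Lie centralizer for all small perturbations of an affine $K$-system, accessible or not. As stated, it is false. Let $H=\mathrm{PSL}_2(\RR)$, let $S=H/\Gamma$ be the unit tangent bundle of a closed hyperbolic surface, and let $a\in H$ be hyperbolic. A closed $1$-form $\omega$ on the surface lifts to $dB$, where $B\colon H\to\RR$ satisfies $B(h\gamma)=B(h)+\rho(\gamma)$ for a homomorphism $\rho\colon\Gamma\to\RR$. On $S\times\TT$ put
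\[f_\omega(h\Gamma,\theta)=\bigl(ah\Gamma,\ \theta+B(ah)-B(h)\bigr).\]
In the coordinate $t=\theta-B(h)$, this is left translation by $(a,0)$ on the quotient of $H\times\TT$ by the lattice $\Gamma_\rho=\{(\gamma,-\rho(\gamma))\}$. If $\rho$ takes an irrational value, then $H\Gamma_\rho$ is dense, and $f_\omega$ is a $K$-system by Dani's criterion (see \cite{DWWX1}).

An arbitrarily $C^\infty$-small change of $\omega$ makes $n\rho$ integral for some $n\ge1$. Then $nt$ is a well-defined invariant function with values in $\TT$. For every $C^1$-small smooth $\psi\colon\TT\to\RR$, the map $\theta\mapsto\theta+\psi(nt)$ belongs to $\Z^\infty(f_\omega)$, so this group is infinite dimensional.
\end{remark}

The first theorem of \cite{DWX} classifies the maps for which $\Z^r(f)$ is transitive, for $r\ge1$, and leaves open the case $r=0$. We reduce that case to the Hilbert--Smith conjecture, which says that a locally compact group acting faithfully and continuously on a connected manifold is a Lie group. The conjecture is known in dimensions at most $3$ \cite{MZ,Par}, and the preprint \cite{OAI} gives a proof in all dimensions. No other result of this paper depends on it.

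\begin{maintheorem}\label{t:trans}
Let $f$ be a homeomorphism of a closed connected topological manifold $M$ for which the Hilbert--Smith conjecture holds. Then $\Z^0(f)$ is transitive if and only if $M$ is a principal $\TT^k\times\ZZ/d\ZZ$-bundle over a topologically homogeneous space, and $f$ is the action of an element that generates a dense subgroup of the structure group.
\end{maintheorem}

Like \cite{ASV,Wil,DWX}, we carry information along $su$-paths. For Theorem~\ref{t:lie} the object carried is the normalized displacement $(g-\id)/\|g-\id\|$ of a small symmetry $g$. Domination alone controls it, even when $g$ is only continuous. Invariant vector fields were used in \cite{DWWX1} to bound the dimension of a given Lie subgroup of $\Z^1(f)$; here we construct them in order to prove that the whole group is Lie.

\section{Preliminaries}\label{s:pre}

\subsection{Partial hyperbolicity}
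A continuous $Df$-invariant splitting $TM=E^1\oplus\dots\oplus E^l$ is \emph{dominated} if, for some $k\ge1$, we have $\|Df^k|_{E^i}\|\,\|(Df^k|_{E^{i+1}})^{-1}\|<1$ at every point and for every $i$. We call $f$ \emph{partially hyperbolic} if it has a dominated splitting $E^s\oplus E^c\oplus E^u$ in which $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. We take all three bundles to be nonzero.

The bundles $E^s,E^u$ are tangent to invariant foliations $\W^s,\W^u$, whose leaves are uniformly as smooth as $f$ \cite{HPS}. For $\ast\in\{s,u\}$, we write $d_\ast$ for the distance in a leaf and $\W^\ast_\delta(x)$ for a closed ball in a leaf. An \emph{$su$-path} is a finite concatenation of paths in these leaves, and $f$ is \emph{accessible} if any two points are joined by one. It is \emph{locally accessible on} an open set $O$ if, for all $x\in O$ and $\eta>0$, the endpoints of the $su$-paths from $x$ of length less than $\eta$ form a neighborhood of $x$.

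We call $f$ \emph{dynamically coherent} if there are invariant foliations $\W^{cs},\W^{cu}$ tangent to $E^c\oplus E^s$ and $E^c\oplus E^u$. They intersect in a center foliation $\W^c$. An \emph{isometric extension} of an Anosov diffeomorphism is a smooth automorphism of a fiber bundle, with compact connected fibers, that covers the Anosov map and preserves a smooth metric on the fibers.

\begin{definition}
Let $r\ge0$. We say that $f$ is \emph{$r$-bunched} if, for some $k\geq 1$, the functions $\nu_s=\|Df^k|_{E^s}\|$, $\nu_u=\|(Df^k|_{E^u})^{-1}\|$ and $c_\pm=\|(Df^k|_{E^c})^{\pm1}\|$ satisfy everywhere
\begin{equation}\label{e:bunch}
\nu_sc_-^r<1,\qquad \nu_uc_+^r<1,\qquad \nu_sc_-c_+^r<1,\qquad \nu_uc_+c_-^r<1.
\end{equation}
It is \emph{$\infty$-bunched} if it is $r$-bunched for every $r$.
\end{definition}

Every partially hyperbolic diffeomorphism is $0$-bunched. If $Df$ preserves a continuous metric on $E^c$, then $f$ is $\infty$-bunched.

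\subsection{Conventions}
We embed $M$ in some $\RR^q$, use the induced metric, and write $\|\cdot\|$ for the supremum norm. A map $h$ defined on $M$ extends to a tubular neighborhood as $\tilde h=h\circ\pi$, where $\pi$ is the nearest point retraction. Let $\Pi_x$ be the projection of $\RR^q$ onto $E^c(x)$ along $E^s(x)\oplus E^u(x)\oplus(T_xM)^\perp$. Then $\Pi_{fx}D\tilde f(x)=Df(x)\Pi_x$.

A map that commutes with $f$ commutes with its iterates. So in proving estimates for such maps we may replace $f$ by an iterate, and assume that for some small $\delta>0$,
\begin{equation}\label{e:dom}
\|Df|_{E^s(z)}\|<\tfrac12\min\{1,m(x)\}\quad\text{whenever }|z-x|\le10\delta,
\end{equation}
where $m(x)=\|(Df|_{E^c(x)})^{-1}\|^{-1}$. We assume the same for $f^{-1}$ and $E^u$. All arguments about $\W^s$ apply to $\W^u$, with $f^{-1}$ in place of $f$.

We take $\delta$ so small that every ball of radius $10\delta$ lies in a foliation chart, with $d_\ast(x,y)\le2|x-y|$ on its plaques. A connected subset of a leaf that lies in a chart lies in a single plaque. Hence the property of mapping leaves into leaves passes to uniform limits, and $\Z_\ast(f)$ is closed in $\Ho(M)$.

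\subsection{A compact space of $su$-paths}
Fix $x_0\in M$. Let $\Gamma_N$ be the compact space of sequences $\gamma=(x_0,\dots,x_N)$ with $x_i\in\W^s_\delta(x_{i-1})$ for odd $i$ and $x_i\in\W^u_\delta(x_{i-1})$ for even $i$. Put $e(\gamma)=x_N$. The following fact is well known; compare \cite{ASV,Wil}.

\begin{lemma}\label{l:paths}
If $f$ is accessible, then $e(\Gamma_N)=M$ for some $N$.
\end{lemma}

\begin{proof}
The compact sets $e(\Gamma_N)$ increase and cover $M$, so one of them has interior by Baire's theorem. If $O$ is open, then so is $\bigcup_{x\in O}\W^\ast_\delta(x)$. By accessibility the interiors of the $e(\Gamma_N)$ therefore cover $M$, and $M$ is compact.
\end{proof}

\subsection{Normal forms and pinching}
This subsection is needed only for Theorem~\ref{t:smooth}(d).

\begin{definition}\label{d:pinched}
We say that $f$ is \emph{pinched} if:
\begin{enumerate}
\item each of $Df|_{E^s}$ and $Df^{-1}|_{E^u}$ has narrow spectrum or is pointwise $\frac12$-pinched, in the sense of \cite{DWX,Kal}; and
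\item there are a dominated splitting $TM=E^1\oplus\dots\oplus E^l$ and $k\ge1$ such that, everywhere and for all $i$,
\[\|Df^k|_{E^i}\|\,\|(Df^k|_{E^i})^{-1}\|\,\max\bigl\{\|Df^k|_{E^s}\|,\ \|(Df^k|_{E^u})^{-1}\|\bigr\}<1.\]
\end{enumerate}
\end{definition}

We use (1) only through the normal form theorem (\cite[Theorem 4.6]{Kal}; see \cite{Sad} for the $\frac12$-pinched case). It provides an integer $d$ and $C^\infty$ diffeomorphisms $\Psi_x\colon\W^s(x)\to E^s(x)$, with $\Psi_x(x)=0$, that depend continuously on $x$ in the $C^\infty$ topology. In these coordinates all the maps $\Psi_{f^nx}f^n\Psi_x^{-1}$, $n\geq 0$, are polynomials of degree at most $d$.

\subsection{Transformation groups}\label{ss:groups}
By the Gleason--Yamabe theorem, a locally compact group is a Lie group if some neighborhood of the identity contains no nontrivial subgroup \cite{MZ}. A continuous action of a Lie group by $C^s$ diffeomorphisms is jointly $C^s$, for $1\le s\le\infty$ \cite{MZ,CM}. Hence, once Theorem~\ref{t:lie} is known, a $C^0$-closed $\Z^s(f)$ is a Lie subgroup of $\Diff^s(M)$ on which the $C^0$ and $C^s$ topologies agree.

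\section{Proof of Theorem~\ref{t:lie}}

\subsection{A convergence criterion}
We state the criterion for tensors of any order $j\ge0$. Theorem~\ref{t:lie} uses only $j=0$, where no bunching is required.

Let $H_j$ be the space of $j$-linear maps $(\RR^q)^j\to\RR^q$, so that $H_0=\RR^q$. Let $\E_j(x)\subset H_j$ consist of the maps that take values in $T_xM$ and vanish when some argument lies in $\ker\Pi_x$. Let $\E^c_j(x)\subset\E_j(x)$ consist of those with values in $E^c(x)$. The derivative of $f$ induces isomorphisms $f_*\colon\E_j(x)\to\E_j(fx)$, which preserve $\E_j^c$. We also write $\Pi_x$ for the projection $T\mapsto\Pi_xT(\Pi_x\,\cdot,\dots,\Pi_x\,\cdot)$ of $H_j$ onto $\E_j^c(x)$.

Let $\X_j$ be the vector space of continuous invariant sections $T$ of $\E^c_j$ such that, for some $C$,
\[|\Pi_x(T(y)-T(x))|\le Cd_\ast(x,y)\qquad\text{for all }y\in\W^\ast_\delta(x),\ \ast\in\{s,u\}.\]

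\begin{prop}\label{p:conv}
Let $f$ be accessible and $j$-bunched. Then a nonzero element of $\X_j$ vanishes nowhere. Moreover, suppose that $T_n\colon M\to H_j$ are continuous, that $\|T_n\|=1$, and that:
\begin{enumerate}[(i)]
\item if $n_k\to\infty$, $z_k\to z$ and $T_{n_k}(z_k)\to T$, then $T\in\E_j(z)$ and $T_{n_k}(f^{\pm1}z_k)\to f_*^{\pm1}T$;
\item there are $C$ and $\eta_n\to0$ such that, for all $y\in\W^\ast_\delta(x)$ and $\ast\in\{s,u\}$,
\[|\Pi_x(T_n(y)-T_n(x))|\le Cd_\ast(x,y)+\eta_n.\]
\end{enumerate}
Then a subsequence of $(T_n)$ converges uniformly to an element of $\X_j$.
\end{prop}

\begin{proof}
We begin with an observation. Let $y\in\W^s(x)$ and $U\in\E^c_j(y)$. Then
\begin{equation}\label{e:unique}
|\Pi_{f^ix}f^i_*U|=O\bigl(d_s(f^ix,f^iy)\bigr)\text{ as }i\to\infty\quad\Longrightarrow\quad U=0.
\end{equation}
Indeed, the distance from $f^ix$ to $f^iy$ tends to $0$, so $|f_*^iU|\le2|\Pi_{f^ix}f_*^iU|$ for large $i$. Hence
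\[|U|\le C\,\|(Df^i|_{E^c(y)})^{-1}\|\,\|Df^i|_{E^c(y)}\|^j\,d_s(f^ix,f^iy).\]
The right side tends to $0$, by the third inequality in \eqref{e:bunch} and the continuity of $\nu_s$. The fourth inequality gives the same statement along $\W^u$.

Suppose that $T\in\X_j$ vanishes at $x$. It then vanishes on the orbit of $x$, and \eqref{e:unique} shows that it vanishes on $\W^s(x)$ and $\W^u(x)$. By accessibility, $T=0$.

Now consider the sequence $T_n$. By (i), each limit value $T$ has $|f_*^iT|\le1$ for all $i\in\ZZ$. The first two inequalities in \eqref{e:bunch} say that $f_*^{-1}$ uniformly expands the elements of $\E_j$ with values in $E^s$, and that $f_*$ uniformly expands those with values in $E^u$. So every limit value lies in $\E^c_j$.

Pass to a subsequence along which $T_n(x_0)$ converges. We claim that it is uniformly Cauchy. If it is not, Lemma~\ref{l:paths} gives $n_k,m_k\to\infty$ and paths $(x_0,x_1^k,\dots,x_N^k)\in\Gamma_N$ such that $(T_{n_k}-T_{m_k})(x_N^k)$ is bounded away from $0$. We may assume that $x_l^k\to x_l$, and that $T_{n_k}(x_l^k)$ and $T_{m_k}(x_l^k)$ converge, for each $l$. Let $U_l\in\E^c_j(x_l)$ be the difference of the two limits. Then $U_0=0$.

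Suppose that $U_{l-1}=0$, and say that the $l$-th leg is stable. Apply (ii) at the points $f^ix_{l-1}^k$ and $f^ix_l^k$, for a fixed large $i$, and let $k\to\infty$. By (i) we obtain
\[|\Pi_{f^ix_{l-1}}f^i_*U_l|\le2C\,d_s(f^ix_{l-1},f^ix_l).\]
So $U_l=0$ by \eqref{e:unique}. By induction $U_N=0$, which is a contradiction. The uniform limit belongs to $\X_j$ by (i) and (ii).
\end{proof}

\subsection{The displacement of a symmetry}

\begin{lemma}\label{l:disp}
Let $f\in\Diff^2(M)$ be partially hyperbolic. There is $C$ such that, if $g\in\Z_\ast(f)$ and $v=g-\id$ has $\|v\|\le\delta$, then
\[|\Pi_x(v(y)-v(x))|\le C\|v\|\bigl(d_\ast(x,y)+\|v\|\bigr)\qquad\text{for all }y\in\W^\ast_\delta(x).\]
\end{lemma}

\begin{proof}
Take $\ast=s$, and put $x_i=f^ix$, $y_i=f^iy$ and
\[U_i=v(y_i)-v(x_i),\qquad d_i=d_s(x_i,y_i)+d_s(gx_i,gy_i).\]
Then $|U_i|\le d_i$. The connected set $g\W^s_\delta(x)$ lies in a leaf and within $2\delta$ of $x$, so it lies in one plaque. Hence $d_0\le3d_s(x,y)+4\|v\|\le7\delta$. Since $|gx_i-x_i|\le\delta$ for every $i$, induction and \eqref{e:dom} give
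\[d_i\le2^{-i}\mu_id_0,\qquad\text{where }\mu_i=m(x_0)\cdots m(x_{i-1}).\]

The relation $gf=fg$ can be written as
\begin{equation}\label{e:v}
v(fz)=A(z,v(z))\,v(z),\qquad A(z,w)=\int_0^1D\tilde f(z+tw)\,dt.
\end{equation}
The function $A$ is Lipschitz, so
\begin{align*}
U_{i+1}&=A(x_i,v(x_i))U_i+\bigl[A(y_i,v(y_i))-A(x_i,v(x_i))\bigr]v(y_i)\\
&=D\tilde f(x_i)U_i+O(\|v\|d_i).
\end{align*}
Projecting onto $E^c$ gives $m(x_i)|\Pi_{x_i}U_i|\le|\Pi_{x_{i+1}}U_{i+1}|+C\|v\|d_i$. Therefore
\[|\Pi_xU_0|\le\frac{|\Pi_{x_n}U_n|}{\mu_n}+C\|v\|\sum_{i<n}\frac{d_i}{\mu_{i+1}}\le C'\bigl(2^{-n}+\|v\|\bigr)d_0 .\]
Now let $n\to\infty$.
\end{proof}

\begin{prop}\label{p:field}
Let $f$ be as in Theorem~\ref{t:lie}, and let $g_n\in\Z_\ast(f)\setminus\{\id\}$ tend to $\id$. Then a subsequence of $X_n=(g_n-\id)/\|g_n-\id\|$ converges uniformly to a nowhere vanishing vector field $X\in\X_0$.
\end{prop}

\begin{proof}
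Apply Proposition~\ref{p:conv} with $j=0$. Limit values of $X_n$ are limits of rescaled chords, so they are tangent to $M$. The rest of (i) follows from \eqref{e:v} and its analogue for $f^{-1}$. Condition (ii) is Lemma~\ref{l:disp}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:lie}}
Fix $p\in M$, and let $Q$ be the orthogonal projection of $\RR^q$ onto $F=\{X(p):X\in\X_0\}$. There are $\varepsilon,c>0$ such that
\begin{equation}\label{e:harnack}
|Q(gx-x)|\ge c\|g-\id\|
\end{equation}
for all $g\in\Z_\ast(f)$ and $x\in M$ with $\|g-\id\|\le2\varepsilon$ and $|x-p|\le\varepsilon$. Otherwise Proposition~\ref{p:field} would give a nowhere vanishing $X\in\X_0$ with $X(p)=QX(p)=0$.

Let $\U=\{g\in\Z_\ast(f):\|g-\id\|\le\varepsilon\}$. For $g,h\in\U$, apply \eqref{e:harnack} to $hg^{-1}$ at the point $gp$. This gives
\begin{equation}\label{e:embed}
|Q(hp)-Q(gp)|\ge c\|h-g\|.
\end{equation}
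So every sequence in $\U$ has a uniformly convergent subsequence. Since $\U=\U^{-1}$, we can make the inverses converge as well, and the limit is then a homeomorphism. As $\Z_\ast(f)$ is closed, $\U$ is compact.

Suppose that $\Z_\ast(f)$ has arbitrarily small nontrivial subgroups. Choose $g_n\ne\id$ with $\sup_i\|g_n^i-\id\|\to0$, and let $X_n\to X$ as in Proposition~\ref{p:field}. For a fixed large $n$ we have $\langle X_n(g_n^ip),X(p)\rangle\ge\frac12|X(p)|^2$ for all $i$. Summing over $0\le i<l$ gives
\[\langle g_n^lp-p,\,X(p)\rangle\ge\tfrac l2\,\|g_n-\id\|\,|X(p)|^2 .\]
This is impossible for large $l$, because $M$ is bounded. By the Gleason--Yamabe theorem, $\Z_\ast(f)$ is a Lie group. It is separable, so it has countably many components.

Finally, \eqref{e:embed} embeds a neighborhood of the identity in $F$, so $\dim\Z_\ast(f)\le\dim F$ by invariance of domain. By Proposition~\ref{p:conv}, evaluation at any point is injective on $\X_0$. Hence $\dim F=\dim\X_0$, and a basis of $\X_0$ is linearly independent at every point. \qed

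\section{Regularity along stable and unstable leaves}

In this section and the next two, $f\in\Diff^\infty(M)$ is partially hyperbolic.

\subsection{Linear equations}
For a vector-valued function $\sigma$ on $M$, let $\nabla^k\sigma$ be its $k$-th covariant derivative along $\W^s$. Put $\|\sigma\|_k=\sum_{i\le k}\|\nabla^i\sigma\|$. When we write $\|\sigma\|_k<\infty$, we mean in particular that $\sigma$ is $C^k$ on each leaf. The leaves are uniformly smooth, so the usual interpolation inequality holds:
\begin{equation}\label{e:interp}
\|\sigma\|_i\le C_k\|\sigma\|^{1-i/k}\|\sigma\|_k^{i/k},\qquad0\le i\le k.
\end{equation}
Tensors along the leaves are treated as vector-valued functions, by means of the embedding in $\RR^q$.

\begin{lemma}\label{l:transfer}
Let $\T\sigma=A\cdot(\sigma\circ f)$, where $A$ is a matrix-valued function.
\begin{enumerate}
\item If $\|A\|\le\theta<1$ and $\|A\|_k,\|\sigma\|_k\le b$, then $\sum_{n\ge0}\T^n\sigma$ converges in $\|\cdot\|_k$. The norm of the sum is bounded in terms of $f$, $k$, $\theta$ and $b$.
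\item If $\sigma=\T\sigma$, and $\|A\|_k\le b_k$ and $\|\sigma\|_k<\infty$ for all $k$, then $\|\sigma\|_k\le C_k\|\sigma\|$. The constants $C_k$ depend only on $f$ and the sequence $(b_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chain rule and \eqref{e:dom} give
\[\|\nabla^k\T\sigma\|\le2^{-k}\|A\|\,\|\nabla^k\sigma\|+C_k\|A\|_k\|\sigma\|_{k-1}.\]
In case (1), induction on the order of the derivative shows that $\|\T^n\sigma\|_k$ decays exponentially. In case (2), take any $k$ with $2^{-k}b_0\le\frac12$. Then $\|\sigma\|_k\le C\|\sigma\|_{k-1}$, and \eqref{e:interp} finishes the proof.
\end{proof}

\subsection{An a priori estimate}
The next proposition replaces normal forms. Its second step is a familiar bootstrap along contracted leaves; compare \cite{dlL}. The first step is what makes the bounds uniform.

\begin{prop}\label{p:leaf}
There are $s_0$, $\varepsilon>0$ and constants $C_k$ such that every $g\in\Z^{s_0}(f)$ with $\|g-\id\|\le\varepsilon$ satisfies $\|g\|_k\le C_k$ for all $k$. The same holds along $\W^u$. One value of $s_0$ works on a $C^1$ neighborhood of $f$.
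\end{prop}

\begin{proof}
Choose $s_0\ge2$ with $2^{-s_0}\|Df^{\pm1}\|<\frac12$. This condition and \eqref{e:dom} are $C^1$-open. Let $k\ge s_0$, and suppose that $\|g\|_k<\infty$. Differentiating $g=f^{-1}\circ\pi\circ g\circ f$ along the leaves gives
\begin{equation}\label{e:top}
\nabla^kg=\T_k(\nabla^kg)+\psi_k .
\end{equation}
Here $\T_k$ is an operator as in Lemma~\ref{l:transfer}. Its coefficient depends smoothly on $g(fx)$ and has norm at most $2^{-k}\|Df^{-1}\|\le\frac12$. The term $\psi_k$ is a finite sum of multilinear expressions
\[b\bigl(x,g(fx)\bigr)\bigl[\nabla^{i_1}g(fx),\dots,\nabla^{i_l}g(fx)\bigr],\qquad1\le i_1,\dots,i_l<k,\quad i_1+\dots+i_l\le k.\]
The coefficients $b$ do not depend on $g$. They are uniformly smooth along the leaves in the first variable, and smooth in the second.

\smallskip\noindent\textbf{Step 1: the bound for $k=s_0$.}
Write $g=\id+v$ and expand each expression. Consider a nonempty product of derivatives of $v$, of orders $i_1,\dots,i_l$ as above, and put $a=(i_1+\dots+i_l)/k$. Then $a\le1$ and $l-a\ge1/k$. By \eqref{e:interp} the product is at most
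\[C\varepsilon^{l-a}\|v\|_k^a\le C\varepsilon^{1/k}(1+\|v\|_k).\]
The same bound holds for $\|v\|_{k-1}$. By \eqref{e:top} we have $\|\nabla^kg\|\le2\|\psi_k\|$, and so
\[\|v\|_k\le C+C\varepsilon^{1/k}\|v\|_k .\]
For small $\varepsilon$ this bounds $\|v\|_k$ independently of $g$.

\smallskip\noindent\textbf{Step 2: induction on $k$.}
Suppose that $\|g\|_k\le C_k$ for some $k\ge s_0$. Then $\psi_k$ and the coefficient of $\T_k$ are bounded in $\|\cdot\|_1$, independently of $g$. By \eqref{e:top}, $\nabla^kg=\sum_n\T_k^n\psi_k$. So Lemma~\ref{l:transfer}(1) bounds $\|g\|_{k+1}$.
\end{proof}

For accessible $f$, we now shrink $\varepsilon$ so that Proposition~\ref{p:leaf} holds and $\U=\{g\in\Z_\ast(f):\|g-\id\|\le\varepsilon\}$ is compact. By the Arzel\`a--Ascoli theorem, the bounds $\|g\|_k\le C_k$ hold on the whole closure of $\U\cap\Z^{s_0}(f)$. On that closure the leafwise derivatives of $g$ at $x$ depend continuously on $(g,x)$.

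\section{Proofs of Theorems~\ref{t:finite} and \ref{t:iso}}

\subsection{Proof of Theorem~\ref{t:finite}}
In the center direction we follow the homogeneity argument of \cite{Wil,DWX,Wa1}. We apply it to germs, so global holonomies are not needed. It rests on three known results.
\begin{itemize}
\item If $f$ is dynamically coherent and $r$-bunched, then the leaves of $\W^c$, $\W^{cs}$ and $\W^{cu}$ are uniformly $C^r$. So are the local stable and unstable holonomies between center leaves \cite{HPS,PSW}.
\item Let $S$ be a locally compact subset of a $C^r$ manifold. If the germs of $S$ at any two of its points are related by a local $C^r$ diffeomorphism of the manifold, then $S$ is a $C^r$ submanifold (\cite{RSS} and \cite[Theorem B]{Wil}).
\item Let $0<\alpha<1$. A function that is uniformly $C^{k,\alpha}$ along two transverse continuous foliations with uniformly $C^{k,\alpha}$ leaves is uniformly $C^{k,\alpha}$ (Journ\'e \cite{Jou}; see \cite[Section 8]{Wil}).
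\end{itemize}

Let $g$ lie in the closure of $\U\cap\Z^s(f)$, with $\varepsilon$ small. We show that $g$ is $C^{r-1}$.

\smallskip\noindent\textbf{Step 1: $gx\in\W^c_\loc(x)$ for all $x$.}
The plaques $\W^u_\loc(gx)$ and $\W^{cs}_\loc(x)$ meet in a unique point $z(x)$, at leaf distance $O(\varepsilon)$ from $gx$ and from $x$. Uniqueness gives $z(fx)=fz(x)$. So $d_u(f^nz(x),f^ngx)$ is bounded for $n\ge0$, which forces $z(x)=gx$. Thus $gx\in\W^{cs}_\loc(x)$, and in the same way $gx\in\W^{cu}_\loc(x)$.

\smallskip\noindent\textbf{Step 2: $g$ is uniformly $C^r$ along $\W^c$.}
An $su$-path $\gamma$ from $x$ to $y$ defines a germ of $C^r$ diffeomorphism $h_\gamma\colon(\W^c(x),x)\to(\W^c(y),y)$. Since $g$ preserves $\W^s$, $\W^u$ and $\W^c$, we have
\begin{equation}\label{e:hol}
g\circ h_\gamma=h_{g\gamma}\circ g\quad\text{near }x\text{ in }\W^c(x).
\end{equation}
By accessibility, the maps $h_\gamma\times h_{g\gamma}$ relate any two germs of the graph of $g$ over a center plaque. This graph is therefore a $C^r$ submanifold. Its projection to the plaque is a $C^r$ homeomorphism, which has a regular point by Sard's theorem. So $g$ is $C^r$ along $\W^c$ near some point $x_0$.

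By Lemma~\ref{l:paths}, every point is reached from $x_0$ by a path $\gamma\in\Gamma_N$. The legs of $g\gamma$ have length at most $6\delta$. Hence \eqref{e:hol} shows that $g$ is $C^r$ along all center leaves, with bounded derivatives.

\smallskip\noindent\textbf{Step 3: conclusion.}
The map $g$ is also uniformly $C^\infty$ along $\W^s$ and $\W^u$. Apply Journ\'e's theorem inside the leaves of $\W^{cs}$, and then to the pair $\W^{cs},\W^u$. We find that $g$ is $C^{r-1}$, and the same argument applies to $g^{-1}$. So $\U\cap\Z^s(f)$ is closed and lies in $\Diff^{r-1}(M)$. A locally closed subgroup is closed, so $\Z^s(f)$ is closed in $\Z_\ast(f)$. Its identity component lies in the group generated by $\U\cap\Z^s(f)$. Section~\ref{ss:groups} completes the proof. \qed

\subsection{Proof of Theorem~\ref{t:iso}}
We use two results of \cite{DWX}, neither of which restricts the base or its spectrum. First, every $f$ that is $C^1$-close to an accessible isometric extension is accessible and dynamically coherent, and its center leaves are the compact fibers of a fibration \cite[Sections 2.3 and 2.4]{DWX}. Second, if such an $f$ is smooth and $1$-bunched, then the elements of $\Z_\ast(f)$ that fix every center leaf form a compact group that acts freely \cite[Section 4.1]{DWX}.

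Take $f$ close enough to $f_0$ to be $(r+1)$-bunched. Theorem~\ref{t:finite} shows that $\Z^s(f)$ is a closed Lie group and that $G$ acts by $C^r$ diffeomorphisms. By Step 1 above, $G$ fixes every center leaf. It is therefore compact and acts freely, which gives (1).

Suppose that $\dim G=\dim E^c$. Theorem~\ref{t:lie} provides a continuous invariant framing of $E^c$, so $f$ is $\infty$-bunched. Theorem~\ref{t:finite} now applies with every $r$, and the action of $G$ is $C^\infty$. Its orbits are open and closed in the center leaves, so they equal those leaves. The splitting $E^s\oplus E^u$ descends to a hyperbolic splitting for the map induced on $M/G$. This gives (2). \qed

\section{Proof of Theorem~\ref{t:smooth}}

In case (a), either $\Z_\ast(f)$ is discrete and there is nothing to prove, or $E^c$ has a continuous invariant framing and we are in case (b). In the other cases we prove the following statement for every $r$.
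\begin{quote}
$(B_r)$\quad Every sequence in $\Z^\infty(f)$ that converges uniformly to $\id$ is bounded in $C^r$.
\end{quote}
This suffices. Indeed, $(B_r)$ says that some $C^0$ neighborhood of $\id$ in $\Z^\infty(f)$ is $C^r$-bounded. If $g_n\in\Z^\infty(f)$ converges to $g$ in $\Ho(M)$, then $g_ng_l^{-1}$ lies in that neighborhood for a fixed large $l$ and all $n\ge l$. So $g$ is $C^{r-1}$, and likewise $g^{-1}$. Thus $\Z^\infty(f)$ is closed, and Section~\ref{ss:groups} applies.

\subsection{Jets of symmetries}
Let $\J^r$ be the bundle of $r$-jets of real functions on $M$. A smooth diffeomorphism $g$ defines linear maps
\[J^r_g(x)\colon\J^r_{gx}\to\J^r_x,\qquad j^r_{gx}\phi\mapsto j^r_x(\phi\circ g).\]
We make $\J^r$ a summand of a trivial bundle and extend $J_g^r(x)$ by zero, so that $J^r_g$ is a matrix-valued function. A family of maps $g$ is $C^r$-bounded exactly when $\|J^r_g\|$ is bounded. If $g$ commutes with $f$, then $J_g^r$ satisfies the linear equation
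\begin{equation}\label{e:jet}
J^r_g(x)=J^r_f(x)\,J^r_g(fx)\,J^r_f(gx)^{-1}.
\end{equation}
For $g\in\U\cap\Z^\infty(f)$, Proposition~\ref{p:leaf} bounds the leafwise derivatives of the coefficients. Lemma~\ref{l:transfer}(2) then gives, along both foliations,
\begin{equation}\label{e:jetbound}
\|J^r_g\|_k\le C_{r,k}\|J^r_g\|\qquad\text{for all }g\in\U\cap\Z^\infty(f).
\end{equation}

\begin{lemma}\label{l:zero}
Let $g_n$ be smooth diffeomorphisms that converge uniformly, with $\|J^r_{g_n}\|\to\infty$. If $W_n=J^r_{g_n}/\|J^r_{g_n}\|$ converges uniformly on an open set, then its limit is zero there.
\end{lemma}

\begin{proof}
For each smooth $\phi$, the functions $\phi\circ g_n/\|J^r_{g_n}\|$ tend uniformly to $0$. Their $r$-jets $W_n(x)j^r_{g_nx}\phi$ converge uniformly on the open set, so they tend to $0$ there. Since $\phi$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The $\infty$-bunched case}
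We use induction on $r$, the case $r=0$ being trivial. Assume $(B_{r-1})$. Suppose that $g_n\to\id$ and that $\Lambda_n=\sup_M|D^r\tilde g_n|\to\infty$. We check that $T_n=\Lambda_n^{-1}D^r\tilde g_n|_M$ satisfies the hypotheses of Proposition~\ref{p:conv}, with $j=r$.

The derivatives of $\tilde g_n$ of order less than $r$ are bounded on $M$. Differentiate $r$ times the identities
\[\tilde g_n=\pi\circ\tilde g_n\circ\pi,\qquad\tilde g_n\circ\widetilde{f^{\pm1}}=\widetilde{f^{\pm1}}\circ\tilde g_n,\]
and divide by $\Lambda_n$. We see that limit values of $T_n$ take values in $TM$, vanish on normal arguments, and transform as tensors under $f^{\pm1}$.

If $X$ is a unit vector in $E^s$ or $E^u$, then $D^r\tilde g_n(X,\cdot,\dots,\cdot)$ is a leafwise derivative of $D^{r-1}\tilde g_n$. It is bounded, by Proposition~\ref{p:leaf} and by \eqref{e:jetbound} at order $r-1$. Since $D^r\tilde g_n$ is symmetric, limit values vanish whenever an argument lies in $E^s\oplus E^u$. This proves (i). Since $\|J^r_{g_n}\|\le C\Lambda_n$, condition (ii) follows from \eqref{e:jetbound} at order $r$.

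So a subsequence of $T_n$ converges uniformly. Along it, $g_n/\Lambda_n$ converges in $C^r$ and tends to $0$ in $C^0$. Hence $T_n\to0$, which contradicts $\|T_n\|=1$. \qed

\subsection{The locally accessible case}
Suppose that $g_n\to\id$ and $\|J^r_{g_n}\|\to\infty$, and let $W_n$ be as in Lemma~\ref{l:zero}. By \eqref{e:jetbound} the $W_n$ are uniformly Lipschitz along $su$-paths. So they are equicontinuous on the open set where $f$ is locally accessible. By the Arzel\`a--Ascoli theorem and Lemma~\ref{l:zero}, they tend to $0$ locally uniformly there.

Let $O\neq\emptyset$ be the largest open set on which $W_n\to0$ locally uniformly. It is $f$-invariant by \eqref{e:jet}. By \eqref{e:jetbound} and interpolation, all leafwise derivatives of $W_n$ also tend to $0$ locally uniformly on $O$.

Let $x\in O$ and $y\in\W^s_R(x)$, and let $b$ bound the norms of the coefficients in \eqref{e:jet}. Taylor's formula along the leaf at $f^ix$ gives, for all $i$ and $k$,
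\[\limsup_n|W_n(y)|\le b^i\limsup_n|W_n(f^iy)|\le C_k\,b^i\,(2^{-i}R)^k.\]
This holds uniformly in $y$ and in $x$, as $x$ ranges over a compact subset of $O$. Fix $k$ with $2^k>b$ and let $i\to\infty$. We conclude that $O$ is a union of stable leaves, and in the same way of unstable leaves. By accessibility $O=M$, which contradicts $\|W_n\|=1$. \qed

\subsection{The pinched case}
We show that $J^r_g$, viewed as a function on the space of $su$-paths, lies in the image of a finite rank operator that depends continuously on $g$. We then work near a symmetry at which the rank is maximal.

Let $\mathcal O=\{g\in\Z^\infty(f):\|g-\id\|<\varepsilon\}$. Its $C^0$ closure $\overline{\mathcal O}$ is compact. Give $Y=\overline{\mathcal O}\times M$ the dynamics $\hat f=\id\times f$ and the leaves $\{g\}\times\W^s(x)$. An object on $Y$ or $M$ is \emph{leafwise smooth} if it is smooth along the leaves and all its leafwise derivatives are continuous. By Proposition~\ref{p:leaf}, the map $(g,x)\mapsto gx$ is leafwise smooth. It sends leaves to leaves and intertwines $\hat f$ with $f$.

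By a \emph{cocycle} we mean a leafwise smooth vector bundle, together with a leafwise smooth automorphism that covers the dynamics. It is \emph{flat} if it preserves a leafwise smooth flat connection along the leaves. It is \emph{triangular} if it has an invariant leafwise smooth filtration with flat quotients. Duals, tensor products, symmetric powers and extensions of triangular cocycles are triangular.

\begin{lemma}\label{l:tri}
If $f$ is pinched, then for every $r$ the bundle $V^r_{(g,x)}=\Hom(\J^r_{gx},\J^r_x)$, with the action \eqref{e:jet}, is a triangular cocycle over $Y$.
\end{lemma}

\begin{proof}
The bundle $\J^r$ has a smooth invariant filtration whose quotients are symmetric powers of $T^*M$. The bundle $V^r$ is built from its pullbacks under $(g,x)\mapsto x$ and $(g,x)\mapsto gx$. So it is enough to show that $TM$ is triangular.

Each $F^i=E^1\oplus\dots\oplus E^i$ is leafwise smooth, by the $C^k$ section theorem \cite{HPS}. Indeed, by domination $F^i$ is an attracting section for the action of $Df^{-1}$ on the Grassmann bundle. The base map $f^{-1}$ expands the leaves, so the theorem applies for every $k$.

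It remains to show that $F=F^i/F^{i-1}$ is flat. This is the standard holonomy of a fiber bunched cocycle (see \cite{ASV}), in infinitesimal form. Let $\nabla^0$ be a leafwise smooth connection on $F$, and let $\nabla^0+\beta$ be its pullback under the cocycle. By Definition~\ref{d:pinched}(2), after passing to an iterate, the pullback operator $\T$ on sections of $(E^s)^*\otimes\End F$ is a uniform contraction. By Lemma~\ref{l:transfer}(1), $\nabla^0+\sum_n\T^n\beta$ is a leafwise smooth invariant connection. Its curvature is a bounded invariant section of $\Lambda^2(E^s)^*\otimes\End F$. Pullback contracts this bundle too, so the curvature vanishes.
\end{proof}

In the next lemma it is essential that $L_y$ is defined on all jets, whether or not they come from invariant sections.

\begin{lemma}\label{l:finite}
Let $f$ be pinched, and let $V$ be a triangular cocycle over $Y$. There are an integer $K$ and, for each $y\in Y$, a linear map $L_y$ from leafwise $K$-jets of sections at $y$ to smooth sections over the leaf of $y$, such that:
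\begin{enumerate}
\item $L_y$ depends continuously on $y$, in the $C^\infty$ topology on compact sets;
\item if $y=(g,x)$ and $\sigma$ is a leafwise smooth invariant section over $\{g\}\times M$, then $\sigma=L_y(j^K_y\sigma)$ on the leaf of $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the length of the filtration, starting from $V=0$. Let $V'$ be its first, flat, term, and suppose that $V''=V/V'$ satisfies the lemma with $K''$ and $L''$. Choose a leafwise smooth splitting $V\cong V'\oplus V''$. An invariant section $\sigma=(\sigma',\sigma'')$ has $\sigma''$ invariant and
\begin{equation}\label{e:ext}
\sigma'=\T\sigma'+B\sigma''.
\end{equation}
Here $\T$ is pullback on $V'$, and $B\colon V''\to V'$ is a fixed leafwise smooth bundle map.

Put $y_i=\hat f^iy$. Use normal form coordinates on the leaf of $y_i$, and trivialize $V'$ over this leaf by parallel transport from $y_i$. Pullback from the leaf of $y_i$ to the leaf of $y$ then becomes
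\[u\mapsto a_i\,(u\circ P_i).\]
Here $a_i$ is a constant linear map, and $P_i$ is a polynomial of degree at most $d$ with $P_i(0)=0$. Since $|P_i|=O(2^{-i})$ on the unit ball, all coefficients of $P_i$ are $O(2^{-i})$.

The cocycle acts linearly on leafwise $K''$-jets of sections of $V''$. For any such jet $p$ at $y$, let $p_i$ be its image at $y_i$, and set $\psi_i(p)=BL''_{y_i}(p_i)$. By compactness of $Y$ there is $b\ge1$ with $\|a_i\|\le b^i$ and $|p_i|\le b^i|p|$.

Choose $l$ with $2^l>b^2$. Let $Ru$ denote $u$ minus its Taylor polynomial of degree $l-1$ at $0$. If $u$ ranges over a $C^\infty$-bounded set, then $(Ru)\circ P_i$ and each of its derivatives are $O(2^{-li})$ on compact sets. Indeed, a term in the chain rule is the product of $D^j(Ru)\circ P_i$, which is $O(2^{-i\max\{l-j,0\}})$, with $j$ derivatives of $P_i$. Hence the series
\[S_y(p)=\sum_{i\ge0}a_i\,\bigl(R\psi_i(p)\bigr)\circ P_i\]
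converges for every jet $p$. It is linear in $p$ and continuous in $y$.

Now let $\sigma$ be invariant, and take $p=j^{K''}_y\sigma''$. Then $\psi_i(p)=B\sigma''$ on the leaf of $y_i$. Write $\sigma'_n$ for the restriction of $\sigma'$ to the leaf of $y_n$. Iterating \eqref{e:ext} gives
\[\sigma'_0=a_n\,(\sigma_n'\circ P_n)+\sum_{i<n}a_i\,(\psi_i(p)\circ P_i).\]
Split $\sigma'_n$ and each $\psi_i(p)$ into Taylor polynomial and remainder. As $n\to\infty$, the contribution of the remainders tends to $S_y(p)$. The Taylor polynomials contribute a polynomial of degree at most $dl$. So $\sigma'_0-S_y(p)$ is a polynomial of degree at most $dl$. If $\mathcal P$ denotes the Taylor polynomial of that degree at $0$, then
\[\sigma'_0=S_y(p)+\mathcal P\bigl(\sigma_0'-S_y(p)\bigr).\]
The right side depends only on $p$ and $j_y^{dl}\sigma'$, and it makes sense for arbitrary jets. Together with $L''_y$, it defines $L_y$ for $K=\max\{K'',dl\}$.
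\end{proof}

We now prove $(B_r)$.

\smallskip\noindent\textbf{Step 1: transport along one leg.}
Choose smooth functions $\phi_i$ and smooth sections $\ell_i$ of $(\J^r)^*$, finitely many in all, such that $\sum_ij^r\phi_i\otimes\ell_i$ is the identity of $\J^r$. Then
\[J^r_g(x)=\sum_ij^r_x(\phi_i\circ g)\otimes\ell_i(gx).\]
The leafwise $K$-jet of the first factor is a linear function of $j_x^{r+K}(\phi_i\circ g)=J_g^{r+K}(x)j_{gx}^{r+K}\phi_i$. The leafwise jets of the second factor are continuous functions on $Y$. So the leafwise $K$-jet of $J^r_g$ at $x$ is the image of $J_g^{r+K}(x)$ under a linear map that depends continuously on $(g,x)\in Y$.

By \eqref{e:jet}, $J_g^r$ is an invariant section of $V^r$. Lemmas~\ref{l:tri} and \ref{l:finite} therefore express $J^r_g(x')$, for $x'\in\W^s_\delta(x)$, as the image of $J^{r+K}_g(x)$ under a linear map that is continuous in $(g,x,x')$. The same is true along $\W^u$.

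\smallskip\noindent\textbf{Step 2: transport along all paths.}
Take $N$ from Lemma~\ref{l:paths}, and apply Step 1 to each of the $N$ legs, starting with the last. We obtain an integer $r'$ and linear maps $L(g,\gamma)$, continuous on $\overline{\mathcal O}\times\Gamma_N$, with
\[J^r_g(e(\gamma))=L(g,\gamma)\,J^{r'}_g(x_0)\qquad\text{for all }g\in\mathcal O,\ \gamma\in\Gamma_N.\]
The points $gx_0$ lie in a small ball, so we may identify the spaces $V^{r'}_{(g,x_0)}$ with one space $\RR^D$. We get linear maps $\mathbf L_g=L(g,\cdot)$ from $\RR^D$ to the Banach space of continuous matrix-valued functions on $\Gamma_N$. They depend continuously on $g$ in norm, and $J^r_g\circ e$ lies in the image of $\mathbf L_g$.

\smallskip\noindent\textbf{Step 3: a symmetry of maximal rank.}
Choose $g_0\in\mathcal O$ at which the rank of $\mathbf L_g$ is largest, and let $E$ be a complement of $\ker\mathbf L_{g_0}$. For $g\in\mathcal O$ near $g_0$, the restriction of $\mathbf L_g$ to $E$ is uniformly bounded below. By maximality of the rank, $\mathbf L_g(E)$ is the whole image of $\mathbf L_g$.

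Suppose that $(B_r)$ fails. Then there are $h_n\to\id$ in $\Z^\infty(f)$ such that $g_n=h_ng_0$ lies in $\mathcal O$ and $\|J^r_{g_n}\|\to\infty$. The normalized jets $W_n$ satisfy $W_n\circ e=\mathbf L_{g_n}p_n$ for a bounded sequence $p_n\in E$. So a subsequence of $W_n\circ e$ converges uniformly. Since $e$ is onto, the same subsequence of $W_n$ converges uniformly on $M$, to a limit of norm $1$. This contradicts Lemma~\ref{l:zero}, and completes the proof of Theorem~\ref{t:smooth}. \qed

\section{Proof of Theorem~\ref{t:trans}}

Effros's theorem \cite{Eff} says that the orbit maps of a continuous transitive action of a Polish group on a Polish space are open. Suppose that a closed group of homeomorphisms acts transitively on a compact metric space. By compactness, it follows that for every $\eta>0$, any two sufficiently close points are related by an element of the group that is $\eta$-close to the identity.

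Suppose first that $\Z^0(f)$ is transitive. If $y$ is close to $x$, write $y=hx$, where $h\in\Z^0(f)$ is $\eta$-close to $\id$. Then $d(f^nx,f^ny)=d(f^nx,hf^nx)\le\eta$ for all $n\in\ZZ$. So the iterates of $f$ are equicontinuous. (For minimal $f$ this conclusion is classical; see \cite{Aus}.) Their closure $K$ is a compact abelian group that commutes with $\Z^0(f)$. The fixed set of an element of $K$ is $\Z^0(f)$-invariant, so $K$ acts freely.

By the Hilbert--Smith conjecture $K$ is a Lie group. It has a dense cyclic subgroup, so $K\cong\TT^k\times\ZZ/d\ZZ$. By Gleason's theorem \cite{Gle}, a free action of a compact Lie group on a completely regular space defines a principal bundle. Finally, $\Z^0(f)$ acts transitively on the base $M/K$, which is therefore homogeneous.

Conversely, let $M\to B$ be a principal $K$-bundle as in the statement. The base $B$ is locally a retract of an open subset of $M$, so it is a compact absolute neighborhood retract. Hence homeomorphisms of $B$ close to the identity are homotopic to it. Homotopic maps pull back isomorphic principal bundles, so these homeomorphisms lift to $K$-equivariant homeomorphisms of $M$. The lifts commute with $f$, and so does $K$. By Effros's theorem for $\Ho(B)$, the orbits of $\Z^0(f)$ are open. Since $M$ is connected, there is only one orbit. \qed

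\begin{thebibliography}{DWWX2}

\bibitem[Aus]{Aus} J. Auslander, \emph{Minimal flows and their extensions}, North-Holland, 1988.

\bibitem[ASV]{ASV} A. Avila, J. Santamaria and M. Viana, Holonomy invariance: rough regularity and applications to Lyapunov exponents, \emph{Ast\'erisque} 358 (2013).

\bibitem[CM]{CM} P. Chernoff and J. Marsden, On continuity and smoothness of group actions, \emph{Bull. Amer. Math. Soc.} 76 (1970).

\bibitem[DWX]{DWX} D. Damjanovi\'c, A. Wilkinson and D. Xu, Transitive centralizer and fibered partially hyperbolic systems, \emph{Int. Math. Res. Not.} 2024, no.~12. Numbering refers to the arXiv version of March 2023.

\bibitem[DWWX1]{DWWX1} D. Damjanovi\'c, A. Wilkinson, C. Wu and D. Xu, The symmetries of affine $K$-systems and a program for centralizer rigidity, arXiv:2504.09084.

\bibitem[DWWX2]{DWWX2} D. Damjanovi\'c, A. Wilkinson, C. Wu and D. Xu, On ergodicity and symmetry for affine systems, arXiv:2611.14187.

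\bibitem[Eff]{Eff} E. G. Effros, Transformation groups and $C^*$-algebras, \emph{Ann. of Math.} 81 (1965).

\bibitem[Gle]{Gle} A. M. Gleason, Spaces with a compact Lie group of transformations, \emph{Proc. Amer. Math. Soc.} 1 (1950).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Jou]{Jou} J.-L. Journ\'e, A regularity lemma for functions of several variables, \emph{Rev. Mat. Iberoamericana} 4 (1988).

\bibitem[Kal]{Kal} B. Kalinin, Non-stationary normal forms for contracting extensions, in \emph{A vision for dynamics in the 21st century}, Cambridge Univ. Press, 2024.

\bibitem[dlL]{dlL} R. de la Llave, Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems, \emph{Comm. Math. Phys.} 150 (1992).

\bibitem[MZ]{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

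\bibitem[OAI]{OAI} OpenAI, The Hilbert--Smith conjecture in every finite dimension, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Par]{Par} J. Pardon, The Hilbert--Smith conjecture for three-manifolds, \emph{J. Amer. Math. Soc.} 26 (2013).

\bibitem[PSW]{PSW} C. Pugh, M. Shub and A. Wilkinson, H\"older foliations, \emph{Duke Math. J.} 86 (1997).

\bibitem[RSS]{RSS} D. Repov\v s, A. Skopenkov and E. \v S\v cepin, $C^1$-homogeneous compacta in $\RR^n$ are $C^1$-submanifolds of $\RR^n$, \emph{Proc. Amer. Math. Soc.} 124 (1996).

\bibitem[Sad]{Sad} V. Sadovskaya, On uniformly quasiconformal Anosov systems, \emph{Math. Res. Lett.} 12 (2005).

\bibitem[Wa1]{Wa1} Z. W. Wang, Local centralizer rigidity near elements of the Weyl chamber flow, arXiv:2309.07282.

\bibitem[Wa2]{Wa2} Z. W. Wang, Local centralizer rigidity for twisted Weyl chamber flows, arXiv:2606.09075.

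\bibitem[Wil]{Wil} A. Wilkinson, The cohomological equation for partially hyperbolic diffeomorphisms, \emph{Ast\'erisque} 358 (2013).

\end{thebibliography}

\end{document}
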